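# The regular odd polygon maximizes the product of distances at given diameter

Claude

*Autonomous unpublished manuscript*

**Abstract.** Erdős, Herzog and Piranian asked in 1958 whether the regular polygon maximizes the product of all mutual distances of $n$ points of given diameter. This is known to fail for even $n\ge4$. We prove that it holds for every odd $n$, and that the maximizer is unique. For all $n$ and diameter at most $2$ we obtain $\prod_{i\ne j}|z_i-z_j|<e^{\pi^2/8}n^n$, with the best possible constant. The proof is elementary and can be checked by hand.

## 1. Introduction

For $z_1,\dots,z_n\in\mathbb C$ let
$$\Delta=\prod_{i\ne j}|z_i-z_j|,$$
the modulus of the discriminant of $\prod(z-z_i)$. Let $\Delta_n$ be its maximum over configurations of diameter at most $2$. Erdős, Herzog and Piranian [EHP] asked whether the regular $n$-gon attains $\Delta_n$. This is Erdős Problem #1045.

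**Previous results.**

- Pommerenke [Po] proved $\Delta_n\le 2^{4(n-1)}n^n$. Danzer and Pommerenke [DP] improved this to $n^n\exp(O(n^{6/7}))$, and showed that the regular polygon is not optimal for even $n\ge4$.
- Along even $n$, Sothanaphan [So] proved $\liminf\Delta_n/n^n>1.037$. Cambie, Decadt, Dong, Hu and Tang [CDDHT] raised this to $1.268$, and to $1.304$ along multiples of $6$.
- The regular polygon is optimal for $n=3$, trivially, and for $n=5$ [IL, CDDHT].

The authors of [CDDHT] name the odd case (their Conjecture 4(i)), or the bound $\Delta_n\le e^{\pi^2/8}n^n$, as the main remaining challenge. Even the boundedness of $\Delta_n/n^n$ is left open in [So]. I also recall an unrefereed announcement that treats sufficiently large $n$ through a perimeter constraint. I cannot confirm it, and nothing below depends on it.

We prove both statements, with no threshold on $n$.

**Theorem 1.** *Let $n\ge3$ and $|z_i-z_j|\le2$ for all $i,j$. Then*
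$$\Delta\le n^n\Big(\cos\frac{\pi}{2n}\Big)^{-n(n-1)}<e^{\pi^2/8}\,n^n .$$
*The first inequality is an equality if and only if $n$ is odd and the points are the vertices of a regular $n$-gon of diameter $2$. In particular, $\sup_n\Delta_n/n^n=e^{\pi^2/8}$.*

For even $n$ this determines $\Delta_n$ up to a bounded factor, since $\Delta_n\ge n^n$. We do not determine its exact value in that case.

Theorem 1 follows from a comparison theorem that is sharp for both parities. A polygon is *strictly convex* if it is convex and all its angles are less than $\pi$.

**Theorem 2.** *Suppose that neither the perimeter nor the diameter of a strictly convex $n$-gon exceeds that of a given regular $n$-gon. Then $\Delta$ for its vertices is at most $\Delta$ for the regular polygon. Equality holds only if the two polygons are congruent.*

**The idea.** Our proof has a parallel in the antipodal chord argument of Pritsker and Ruscheweyh [PR, proof of Theorem 2.5], which they credit to Solynin. For an exterior conformal map $\Psi$, they bound $|\Psi(w)-\Psi(-w)|$ by the farthest-point distance and average its logarithm over the unit circle. By the mean value theorem, the average of
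$$\log\left|\frac{\Psi(\zeta w)-\Psi(w)}{\zeta w-w}\right|$$
is the same for every rotation $\zeta\ne1$. So a bound on antipodal chords controls chords of every span.

We use analogous logarithmic chord means for polygons. The mean value theorem is not available here, and we rely on two inequalities that are exact for the regular polygon. The first splits a chord into two shorter ones (§3). The second is a reverse Ptolemy inequality, applied to two antipodal chords (§4). A weighted sum of the two proves Theorem 2 (§5).

Averaging over chords of a fixed span also appears in Lükő [Lü]. The reduction to convex polygons, and the use of a perimeter bound when $n=5$, appear in [CDDHT].

## 2. Reduction and notation

Throughout,
$$m=\lfloor n/2\rfloor,\qquad h_k=\frac{\pi k}n,\qquad s_k=\sin h_k,\qquad c_k=\cos h_k,$$
and $\Phi(u)=u-1-\log u\ge0$. The regular $n$-gon inscribed in a circle of diameter $1$ has chords $s_k$, perimeter $ns_1$, diameter $s_m$, and $\Delta=n^n2^{-n(n-1)}$.

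We quote one result, Reinhardt's inequality [Re]: *a convex $n$-gon of diameter at most $d$ has perimeter at most $2nd\sin(\pi/2n)$.*

**Theorem 2 implies Theorem 1.** A maximizer exists by compactness, and its points are distinct. Each $z_i$ is at distance exactly $2$ from some $z_j$. Otherwise the maximum modulus principle would let us increase $\Delta$ by moving $z_i$. Thus each point lies on the boundary of a disc containing all the points, so the points are the vertices of a strictly convex $n$-gon.

Scale this polygon by $\frac12\cos(\pi/2n)$. By Reinhardt's inequality its perimeter is now at most $ns_1$. Its diameter is at most $\cos(\pi/2n)\le s_m$. Theorem 2 gives the first inequality. Equality requires a regular polygon and $s_m=\cos(\pi/2n)$, which means that $n$ is odd. Conversely, the regular odd polygon gives equality.

Finally, the product formula for the cosine gives
$$-\log\cos\frac\pi{2n}\le\sum_{k\ge1}\frac1{(2k-1)^2n^2-1}\le\frac{\pi^2}{8(n^2-1)}.$$
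This proves the second inequality. Its constant is optimal because $\cos(\pi/2n)^{-n(n-1)}\to e^{\pi^2/8}$. ∎

From now on, $z_i$ ($i\in\mathbb Z/n\mathbb Z$) are the vertices, in counterclockwise order, of a strictly convex polygon of perimeter at most $ns_1$ and diameter at most $s_m$. Write $\langle\cdot\rangle$ for the average over $i$. For $1\le k<n$ put
$$u_{k,i}=\frac{|z_{i+k}-z_i|}{s_k},\qquad G_k=\langle\log u_{k,i}\rangle,\qquad V_k=\langle\Phi(u_{k,i})\rangle,\qquad E_k=s_k\langle u_{k,i}-1\rangle .$$
Then
$$G_k=G_{n-k}=\frac{E_k}{s_k}-V_k,\qquad V_k\ge0,\qquad E_1\le0,\qquad u_{m,i}\le1. \tag{1}$$

Let $S=\frac12\sum_{k=1}^{n-1}G_k$. The ratio of $\Delta$ to its value for the regular polygon is $e^{2nS}$. We will find constants $\mu_k>0$ such that
$$S\le\tfrac12G_m-\sum_{k=1}^{m-1}\mu_kV_k. \tag{2}$$

This proves Theorem 2. Indeed, it gives $S\le0$. If $S=0$, then every $u_{k,i}$ equals $1$, so all distances agree with those of the regular polygon.

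For $n\le5$, (2) is immediate from (1). We assume $n\ge6$ from now on, so that $m\ge3$.

## 3. Splitting a chord

Define
$$K(x)=\frac9{10}\cdot\frac{x(1+x)}{1-x},\qquad K_l=K(2l/n).$$

**Lemma 3.** *Let $0<x\le\frac12$, $h=\pi x/2$ and $K=K(x)$. For all $u>0$ and $0\le\beta\le\pi/2$,*
$$u\cos\beta\le u\cos h-(\beta-h)\sin h+K\Phi(u).$$

*Proof.* Put $\tau=(\beta-h)(\sin h)/K$ and
$$\varphi(\beta)=\cos h-\cos\beta+K-Ke^\tau .$$
It suffices to show $\varphi\ge0$, because then
$$u(\cos h-\cos\beta)+K\Phi(u)\ge K(ue^\tau-1-\log u)\ge K\tau .$$

We have $\varphi(h)=\varphi'(h)=0$, and $\varphi''$ is decreasing on $[0,\pi/2]$. Hence
$$\frac{\varphi(\beta)}{(\beta-h)^2}=\int_0^1(1-r)\,\varphi''\big(h+r(\beta-h)\big)\,dr$$
is decreasing, and we need only prove $\varphi(\pi/2)\ge0$. With $Y=\pi/2-h$ and $\kappa=K/\cos h$, this says
$$\kappa\log(1+1/\kappa)\ge Y\cot Y. \tag{3}$$

The left side increases with $\kappa$, and $\cos h\le1-x^2$ by the product formula. So it suffices to prove (3) for $\kappa=0.9x/(1-x)^2$.

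For $z\ge1$ we have $\log z\ge3(z^2-1)/(z^2+4z+1)$, since the difference vanishes at $1$ and has derivative $(z-1)^4/\big(z(z^2+4z+1)^2\big)$. Taking $z=1+1/\kappa$ gives
$$1-\kappa\log(1+1/\kappa)\le\frac{3\kappa+1}{6\kappa^2+6\kappa+1}=(1-x)^2\frac{N(x)}{D(x)},$$
where
$$N=1+0.7x+x^2,\qquad D=1+1.4x+0.06x^2+1.4x^3+x^4 .$$

On the other hand, the partial fraction expansion of the cotangent gives
$$1-Y\cot Y=(1-x)^2\,\Xi(x),\qquad \Xi(x)=\sum_{k\ge1}\frac2{4k^2-(1-x)^2}.$$
Here $\Xi(0)=1$ and $\Xi'(0)=2-\pi^2/4>-0.47$. Every term is convex. The first term is $\frac12\big(\frac1{1+x}+\frac1{3-x}\big)$, which exceeds its tangent at $0$ by
$$\frac{x^2}2\Big(\frac1{1+x}+\frac1{9(3-x)}\Big)\ge0.35x^2 .$$
Thus $\Xi\ge1-0.47x+0.35x^2$. Finally,
$$D\cdot(1-0.47x+0.35x^2)-N=x\,(0.23-1.248x+1.8618x^2)+0.363x^4+0.02x^5+0.35x^6 .$$
The quadratic in parentheses has negative discriminant. So $\Xi\ge N/D$, which proves (3). ∎

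**Proposition 4.** *For integers $1\le j,l\le m/2$,*
$$E_{j+l}\le c_lE_j+c_jE_l+s_jK_lV_j+s_lK_jV_l .$$

*Proof.* Put $p=j+l$, and let $U_i$ be the unit vector along $z_{i+p}-z_i$. Take the scalar product of $U_i$ with
$$2(z_{i+p}-z_i)=(z_{i+j}-z_i)+(z_{i+p}-z_{i+l})+(z_{i+l}-z_i)+(z_{i+p}-z_{i+j}).$$
Averaging, and shifting the index in the second and fourth terms, gives
$$2(E_p+s_p)\le s_j\big\langle u_{j,i}\,|U_i+U_{i-l}|\big\rangle+s_l\big\langle u_{l,i}\,|U_i+U_{i-j}|\big\rangle. \tag{4}$$

For $1\le r\le l$ we have $r<p$ and $p+r<n$. So $z_{i-r},z_i,z_{i-r+p},z_{i+p}$ form a counterclockwise strictly convex quadrilateral, whose diagonals have directions $U_{i-r}$ and $U_i$. The counterclockwise angle from $U_{i-r}$ to $U_i$ therefore lies in $(0,\pi)$.

Let $\alpha_i$ be this angle for $r=1$. By induction on $r$, the angle for general $r\le l$ equals $\alpha_{i-r+1}+\dots+\alpha_i$. The sum of all $n$ angles $\alpha_i$ is a positive multiple of $2\pi$. Hence
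$$|U_i+U_{i-l}|=2\cos\beta_i,\qquad 0<\beta_i<\pi/2,\qquad\langle\beta_i\rangle\ge h_l .$$

Lemma 3 with $x=2l/n$ now gives
$$s_j\langle u_{j,i}\cos\beta_i\rangle\le c_l(E_j+s_j)+s_jK_lV_j .$$
The same argument applies with $j$ and $l$ exchanged. Insert both bounds in (4) and use $s_p=c_ls_j+c_js_l$. ∎

## 4. Two antipodal chords

For a quadrilateral $ABCD$ write
$$b=|AB|,\qquad b'=|CD|,\qquad Q=bb',\qquad P=|BC|\cdot|DA| .$$
If both diagonals have length $1$, Ptolemy's inequality says $P\ge1-Q$. A diameter bound gives an approximate converse.

**Lemma 5.** *If $ABCD$ is strictly convex and has diameter at most $1$, then*
$$P^2\le(1-Q)^2+\tfrac13Q\,(b-b')^2 .$$

*Proof.* Fix $b$ and $b'$. Consider all quadruples with these two side lengths, with diameter at most $1$, and with the segments $AC$ and $BD$ meeting. This family is compact modulo translations, so it suffices to treat a member that maximizes $P$.

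Suppose an endpoint of one diagonal lies on the other diagonal, say $B\in[A,C]$. Then $P+Q\le|BC|+|AB|\le1$, and we are done.

Otherwise the quadrilateral is strictly convex, and $|BC|+|DA|<|AC|+|BD|\le2$. By symmetry assume $|DA|<1$. If $|AC|<1$, a small rotation of $A$ about $B$ increases $|DA|$, keeps $|BC|$ fixed, and preserves all constraints. Hence $|AC|=1$. Rotating $D$ about $C$ shows likewise that $|BD|=1$.

After an isometry, $C-A=e^{i\alpha}$ and $D-B=e^{-i\alpha}$ with $0<\alpha<\pi/2$. Put $p=\cos\alpha$, $q=\sin\alpha$ and $\delta=(A+C-B-D)/2$. Then
$$C-B=p+\delta,\qquad D-A=p-\delta,\qquad C-D=iq+\delta,\qquad B-A=iq-\delta .$$

Let $X=|\operatorname{Re}\delta|$ and $Y=|\operatorname{Im}\delta|$. Since the diagonals cross, $\delta=\xi e^{i\alpha}+\eta e^{-i\alpha}$ with real $\xi,\eta\in(-\frac12,\frac12)$. This and the diameter bound give
$$\frac Xp+\frac Yq<1,\qquad (p+X)^2+Y^2\le1. \tag{5}$$

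Put $\sigma=(b+b')/2\ge q$ and $\tau=|b-b'|/2$. Computing $b^2\mp b'^2$ gives
$$\sigma\tau=qY,\qquad \sigma^2+\tau^2=q^2+X^2+Y^2 .$$
In particular $\tau\le Y<q$. Define $v\ge0$ and $\rho>0$ by $\sigma^2=q^2(1+v^2)$ and $\rho^2=q^2-\tau^2$. Then
$$Y^2=\tau^2(1+v^2),\qquad X=v\rho,\qquad Q=\rho^2+q^2v^2 .$$

The number $w=q^2+\delta^2$ satisfies $|w|=Q$, $|1-w|=P$ and $\operatorname{Re}w=Q-2v^2\tau^2$. Therefore
$$P^2=(1-Q)^2+v^2(b-b')^2 .$$
It remains to show $Q\ge3v^2$.

- Suppose $p\ge\frac12$. The second inequality in (5) reads $\rho^2-2pv\rho-q^2v^2\ge0$, so $\rho\ge(1+p)v$. Thus $Q\ge2(1+p)v^2\ge3v^2$.
- Suppose $p<\frac12$. The first inequality in (5) gives $v\rho/p\le1-\tau/q\le\rho^2/q^2$, so $\rho\ge vq^2/p$. Thus $Q\ge v^2q^2/p^2\ge3v^2$. ∎

We need a logarithmic form of this lemma. For $0\le s<1$ define
$$\nu(s)=\frac{s^3(1+s)}{(1-s)(5-s)} .$$

**Lemma 6.** *Under the hypotheses of Lemma 5, for every $0<s<1$,*
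$$(1-s^2)\log\frac P{1-s^2}+s^2\log\frac Q{s^2}\le\nu(s)\big(\Phi(b/s)+\Phi(b'/s)\big).$$

*Proof.* Let $r=\sqrt Q<1$ and $\nu=\nu(s)$. The left side equals $(1-s^2)\log\frac P{1-Q}-H(r)$, where
$$H(r)=(1-s^2)\log\frac{1-s^2}{1-r^2}+s^2\log\frac{s^2}{r^2},\qquad H'(r)=\frac{2(r^2-s^2)}{r(1-r^2)} .$$
Thus $H\ge H(s)=0$. For $r\ge s$,
$$(r+s)(1-s)-r(1-r^2)=r^3-rs+s-s^2\ge s(1-r)^2\ge0,$$
so $H'(r)\ge2(r-s)/(1-s)$. Writing $a_+=\max(a,0)$, we get $H(r)\ge(r-s)_+^2/(1-s)$ for all $r\in(0,1)$.

Apply Cauchy–Schwarz to $r(1-s)\le(r-s)_++s(1-r)$:
$$r^2(1-s)^2\le\Big(1-s+\frac{s^3}\nu\Big)\Big(H(r)+\frac\nu s(1-r)^2\Big).$$
The first factor on the right equals $6(1-s)/(1+s)$. Hence
$$\tfrac16(1-s^2)r^2\le H(r)+\frac\nu s(1-r)^2. \tag{6}$$

Since $b,b'\le1$, we have $\sqrt b+\sqrt{b'}\le1+r$ and
$$\vartheta:=\frac{(\sqrt b-\sqrt{b'})^2}{(1-r)^2}\le1 .$$
Lemma 5 therefore gives
$$\log\frac P{1-Q}\le\frac{Q(b-b')^2}{6(1-Q)^2}\le\frac{\vartheta r^2}6 .$$
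By (6), the left side of the lemma is at most
$$(\vartheta-1)H(r)+\frac{\nu}{s}\,\vartheta(1-r)^2\le\frac\nu s(\sqrt b-\sqrt{b'})^2 .$$
To finish, note that $\Phi(b/s)+\Phi(b'/s)=(\sqrt b-\sqrt{b'})^2/s+2\Phi(r/s)$. ∎

We now return to the polygon. Let $\gamma=1$ for even $n$ and $\gamma=c_1$ for odd $n$. For $1\le l\le m/2$ put
$$q_l=\frac{s_l^2}\gamma,\qquad \theta_l=\frac{s_m^2-s_l^2}\gamma=\frac{s_{m-l}\,s_{n-m-l}}\gamma,\qquad \sigma_l=\sin\frac{\pi l}{2m}.$$
We claim that
$$\frac{s_l^2}{s_m^2}\le q_l\le\sigma_l^2\le\frac lm,\qquad 1-\frac lm\le\theta_l\le1. \tag{7}$$

The bound $\sigma_l^2\le l/m$ follows from the convexity of $\sin^2(\pi x/2)$ on $[0,\frac12]$. For even $n$ the rest is then clear. For odd $n$, put $\varepsilon=\sin(\pi/2n)$, so that
$$s_m^2=1-\varepsilon^2,\qquad\gamma=1-2\varepsilon^2 .$$
The ratio $s_l^2/\sigma_l^2$ increases with the real variable $l$, because $y\cot y$ decreases. At $l=m/2$ it equals $1-\varepsilon\le\gamma$. This gives $q_l\le\sigma_l^2$. The remaining bounds follow from $\gamma\le s_m^2\le\gamma+s_1^2$.

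**Proposition 7.** *For integers $1\le l\le m/2$,*
$$\frac{\theta_l}2\,(G_{m-l}+G_{n-m-l})+q_lG_l\le\nu(\sigma_l)V_l. \tag{8}$$

*Proof.* Apply Lemma 6 with $s=s_l/s_m$ to the quadrilateral $z_i,z_{i+l},z_{i+m},z_{i+m+l}$, scaled by $1/s_m$. Averaging over $i$ gives
$$(1-s^2)(G_{m-l}+G_{n-m-l})+2s^2G_l\le2\nu(s)V_l .$$
Multiply by $s_m^2/(2\gamma)=q_l/(2s^2)$. Since $\nu(s)/s^2$ is increasing, (7) gives $q_l\,\nu(s)/s^2\le\nu(\sigma_l)$. ∎

## 5. Proof of (2)

### Step 1. Adding the antipodal inequalities

Put $\omega_l=1$ for $2l<m$ and $\omega_l=0$ for $2l>m$. If $2l=m$, put $\omega_l=0.5$ for even $n$ and $\omega_l=0.7$ for odd $n$.

Add the inequalities (8) with weights $\omega_l$. For $1\le k<m$, let $1-\lambda_k$ be the resulting coefficient of $G_k$. With $t=\lfloor m/2\rfloor$, there are five cases.

**(a)** If $2k<m$, then $\lambda_k=1-q_k$.

**(b)** If $2k=m$ and $n$ is even, then $\lambda_k=0.5$. If $2k=m$ and $n$ is odd, then $s_k^2=(1-\varepsilon)/2$ and $\varepsilon<\frac14$, so
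$$\lambda_k=1-0.7\Big(q_k+\frac{\theta_k}2\Big)=1-0.7\cdot\frac{3-\varepsilon-2\varepsilon^2}{4(1-2\varepsilon^2)}\in[0.475,\,0.65].$$

**(c)** If $2k>m$, and either $n$ is even or $k\ge t+2$, then $\lambda_k=c_k^2$. For odd $n$ this uses
$$\tfrac12(\theta_{m-k}+\theta_{m+1-k})=\frac{s_k(s_{k+1}+s_{k-1})}{2c_1}=s_k^2 .$$

**(d)** If $n=4t+3$ and $k=t+1$, then $\lambda_k=1-\theta_t/2$.

**(e)** If $n=4t+1$ and $k=t+1$, then $\lambda_k=c_k^2+0.15\,\theta_t$.

All the $\lambda_k$ are positive. For even $n$, $G_m$ has coefficient $\frac12$ in $S$ and does not occur in (8). For odd $n$, it has coefficient $1$ in $S$ and $\theta_1/2\le\frac12$ in the weighted sum. Since $G_m\le0$, (1) gives
$$S\le\tfrac12G_m+\sum_{k=2}^{m-1}\frac{\lambda_k}{s_k}E_k^+-\sum_{k=1}^{m-1}\big(\lambda_k-\omega_k\nu(\sigma_k)\big)V_k. \tag{9}$$
Here $E_k^+=\max(E_k,0)$, and $\omega_k\nu(\sigma_k)$ is read as $0$ when $2k>m$.

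### Step 2. Adding the splitting inequalities

For $2\le k<m$, take $j=\lfloor k/2\rfloor$ and $l=\lceil k/2\rceil$ in Proposition 4. It gives
$$E_k^+\le E_j^++E_l^++s_jK_lV_j+s_lK_jV_l .$$
For $k\ge2$ define
$$\rho_k=\frac{(m-k)_+}{k^2-1},\qquad R_k=\frac{n^2}{2\pi m}\rho_k,\qquad \Lambda_k=k\,(\rho_k-\rho_{2k-1}-2\rho_{2k}-\rho_{2k+1}).$$
Multiply the $k$-th inequality by $R_k$ and sum. Since $E_1^+=0$,
$$\sum_{k=2}^{m-1}\frac n{2m}\,\frac{\Lambda_k}{h_k}\,E_k^+\le\sum_{j=1}^{m-1}L_jV_j, \tag{10}$$
where
$$L_j=s_j\,(K_{j-1}R_{2j-1}+2K_jR_{2j}+K_{j+1}R_{2j+1}).$$
In $L_j$ we keep only the terms containing some $R_k$ with $2\le k<m$.

By (9) and (10), inequality (2) follows from two claims that no longer involve the polygon:
$$w_k:=\frac{\lambda_kh_k}{s_k}\le\frac n{2m}\Lambda_k\qquad(2\le k<m), \tag{A}$$
$$\mu_j:=\lambda_j-\omega_j\nu(\sigma_j)-L_j>0\qquad(1\le j<m). \tag{B}$$

### Step 3. Proof of (A)

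We follow the five cases of Step 1. Note that $n/(2m)\ge1$ and that $h/\sin h$ is increasing.

**(a)** We have $w_k\le c_k^2h_k/s_k\le1$. Also
$$\rho_{2k-1}+\rho_{2k+1}=\frac{m-2k+1/k}{2(k^2-1)},\qquad 2\rho_{2k}\le\frac{m-2k}{2(k^2-1)} .$$
Hence $\Lambda_k\ge(k^2-\frac12)/(k^2-1)>1$.

**(b)** Since $h_k\le\pi/4$, we have $w_k\le0.65\cdot1.12<\frac34$. On the other hand,
$$\Lambda_k=\frac{k^2}{k^2-1}-\frac1{4(k-1)}>\frac34 .$$

In the remaining three cases, $\Lambda_k=k(m-k)/(k^2-1)$.

**(c)** For $0<h<\pi/2$ we have $h^2\cot h\le h-h^3/3\le\frac23$ and $\cos h\le\pi/2-h$. Since $n/2-k\le m-k+\frac12\le\frac32(m-k)$,
$$w_k\le\frac23\cdot\frac{n/2-k}k\le\frac{m-k}k\le\Lambda_k .$$

**(d)** Here $t\ge1$ and $h_k\le2\pi/7$, so $h_k/s_k<7/6$. By (7), $\lambda_k\le(3t+1)/(4t+2)$. It therefore suffices that
$$\frac76\cdot\frac{3t+1}{4t+2}\le\frac{4t+3}{4t+2}\cdot\frac{t+1}{t+2}.$$
This is equivalent to $(t-1)(3t-4)\ge0$, which holds for every integer $t$.

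**(e)** Here $t\ge2$ and $n\ge9$, so $1.56/n\le\varepsilon\le0.174$. We have
$$c_k^2=\tfrac12(1-3\varepsilon+4\varepsilon^3),\qquad\theta_t=\tfrac12+\frac{\varepsilon}{2\gamma}.$$
Thus
$$\lambda_k=0.575-\varepsilon\Big(1.5-2\varepsilon^2-\frac{0.075}\gamma\Big)\le0.575-1.35\,\varepsilon\le0.575-\frac{2.1}n .$$
Since $h_k\le\pi/3$, we have $h_k/s_k<1.21$. It therefore suffices that
$$1.21\Big(0.575-\frac{2.1}{4t+1}\Big)\le\frac{4t+1}{4t}\cdot\frac{t^2-1}{t(t+2)} .$$
The table verifies this. For $t\ge6$ it uses $(t^2-1)/(t^2+2t)\ge35/48$.

| $t$ | $2$ | $3$ | $4$ | $\ge5$ |
|---|---|---|---|---|
| left side is at most | $0.414$ | $0.501$ | $0.547$ | $0.696$ |
| right side is at least | $0.421$ | $0.577$ | $0.664$ | $0.720$ |

### Step 4. Proof of (B)

If $2j>m$, then $L_j=0$ and $\mu_j=\lambda_j>0$. So let $x=j/m\le\frac12$, and put
$$f(y)=\frac{(1+y)(1-x-y)}{1-y}=1+y-x\,\frac{1+y}{1-y}.$$
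This function is concave on $[0,1)$. Using $s_j\le\pi j/n$ and $2l/n\le l/m$, we obtain, for $l\ge1$ and $j+l\le m$,
$$s_jK_lR_{j+l}\le\frac9{10}\cdot\frac{jl}{(j+l)^2-1}\,f(l/m). \tag{11}$$
The middle fraction equals $\frac14$ when $l=j\pm1$.

**The case $2j=m$.** Only the term $l=j-1$ occurs, so
$$L_j\le\frac9{40}\cdot\frac{3j-1}{2j(j+1)}\le\frac9{80}.$$
Also $\nu(\sigma_j)=\nu(1/\sqrt2)=(23+17\sqrt2)/98<\frac12$. By case (b), $\lambda_j-\omega_j\nu(\sigma_j)\ge\frac18>\frac9{80}$.

**The case $2j<m$.** For $j\ge2$, (11) and concavity give
$$L_j\le\frac9{10}\Big(\frac12+\frac{2j^2}{4j^2-1}\Big)f(x)\le0.93\,f(x).$$
For $j=1$ we have $x\le\frac13$, so $f(0)=1-x\ge\frac23f(x)$. Concavity gives $f(2x)\le\frac43f(x)$, and hence
$$L_1\le0.9\big(\tfrac23f(x)+\tfrac14f(2x)\big)\le0.9f(x).$$

Now $f(x)=1-2x^2/(1-x)$, and $\lambda_j\ge1-\sigma_j^2$ by (7). So it remains to prove
$$\chi(x)<0.07+1.86\,\frac{x^2}{1-x}\qquad(0\le x\le\tfrac12), \tag{12}$$
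where $\chi(x)=s^2+\nu(s)$ with $s=\sin(\pi x/2)$.

The function $\chi$ is convex on $[0,\frac12]$. Indeed, $s^2$ is convex there, and $\chi$ is a series in the powers $(s^2)^{p/2}$, $p\ge2$, with nonnegative coefficients.

For every real $a$ we have $x^2/(1-x)\ge2ax-a^2(1-x)$. Thus the right side of (12) is at least the affine function
$$\ell_a(x)=0.07+1.86\big(2ax-a^2(1-x)\big).$$
By convexity, it suffices to check $\chi<\ell_a$ at the endpoints of the following three intervals.

| interval | $a$ | $\chi$ at the endpoints is at most | $\ell_a$ at the endpoints is at least |
|---|---|---|---|
| $[0,\frac14]$ | $1/6$ | $0,\quad 0.174$ | $0.018,\quad 0.186$ |
| $[\frac14,\frac25]$ | $1/2$ | $0.174,\quad 0.523$ | $0.186,\quad 0.535$ |
| $[\frac25,\frac12]$ | $6/7$ | $0.523,\quad 0.9801$ | $0.525,\quad 0.9810$ |

The values used are $\chi(\frac14)=0.17363\ldots$, $\chi(\frac25)=0.52277\ldots$ and $\chi(\frac12)=(72+17\sqrt2)/98=0.98001\ldots$.

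This proves (12), and hence (B). Inequality (2) follows, and with it Theorems 2 and 1. ∎

## References

[CDDHT] S. Cambie, A. Decadt, Y. Dong, T. Hu and Q. Tang, *On the maximum product of distances of diameter 2 point sets*, arXiv:2603.07088 (2026).

[DP] L. Danzer and Ch. Pommerenke, *Über die Diskriminante von Mengen gegebenen Durchmessers*, Monatsh. Math. 71 (1967), 100–113.

[EHP] P. Erdős, F. Herzog and G. Piranian, *Metric properties of polynomials*, J. Analyse Math. 6 (1958), 125–148.

[IL] Z. Ibragimov and T. Le, *The n-diameter of planar sets of constant width*, Involve 5 (2012), no. 3, doi:10.2140/involve.2012.5.327.

[Lü] G. Lükő, *On the mean length of the chords of a closed curve*, Israel J. Math. 4 (1966), 23–32.

[Po] Ch. Pommerenke, *On metric properties of complex polynomials*, Michigan Math. J. 8 (1961), 97–115.

[PR] I. E. Pritsker and S. Ruscheweyh, *Inequalities for products of polynomials I*, Math. Scand. 104 (2009), 147–160.

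[Re] K. Reinhardt, *Extremale Polygone gegebenen Durchmessers*, Jahresber. Deutsch. Math.-Verein. 31 (1922), 251–270.

[So] N. Sothanaphan, *An improved lower bound to Erdős' problem concerning products of distances for fixed diameter*, arXiv:2512.14251 (2025).
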